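\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\td}{\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Pathwise uniqueness for stable branching in higher dimensions]{Pathwise uniqueness and its failure for super-Brownian motion with stable branching:\\ dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\partial_tu=\frac12\Delta u+u^{1/\alpha}\dot L$ on $\R^d$, where $\dot L$ is a one-sided stable noise of index $\alpha=1+\beta$. For $0<\beta<2/d$ it describes the density of super-Brownian motion with stable branching. We show that pathwise uniqueness undergoes a transition in every dimension $d\ge2$. If $\beta$ is close to $2/d$, then for every non-zero initial measure pathwise uniqueness fails and there is no strong solution. For $\beta$ below a bound that strictly exceeds $2/(d+2)$, pathwise uniqueness holds for compactly supported initial measures. The planar case serves as an example.
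\end{abstract}

\maketitle

\section{Introduction}
Super-Brownian motion with branching mechanism $\lambda^{1+\beta}$ is the scaling limit of critical branching random walks with heavy-tailed offspring. It has a density at fixed times exactly when $\beta<2/d$ (Fleischmann (1988)). Mytnik (2002) showed that, throughout this range, the density solves a heat equation driven by stable noise and that the solution is unique in law. He left open whether the noise determines the solution. The progress made since then concerns the line. For $d\ge2$ the density is unbounded on every open set that it charges (Mytnik \& Perkins (2003)), so arguments based on its H\"older continuity do not apply. In this paper we show that, in each dimension $d\ge 2$, the answer is positive for some values of $\beta$ and negative for others.

\subsection*{Setting}
Fix $d\ge2$ and $0<\beta<2/d$, and put
\[
\alpha=1+\beta,\qquad \gamma=1-\frac{d\beta}2>0,\qquad
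\nu(\td z)=\frac{\alpha\beta}{\Gamma(1-\beta)}z^{-1-\alpha}\td z\quad(z>0).
\]
Thus $\int(e^{-\lambda z}-1+\lambda z)\nu(\td z)=\lambda^\alpha$. Let $N$ be an $(\F_t)$-Poisson random measure on $\R_+\times\R^d\times(0,\infty)$ with intensity $\td t\,\td x\,\nu(\td z)$, and let $\tilde N$ be its compensated version. A \emph{solution} started from a finite measure $\mu$ is an adapted c\`adl\`ag process $X$ of finite nonnegative measures such that $X_t(\td x)=u_t(x)\td x$ for a.e.\ $t$, with $u$ predictable, and
\begin{equation}\label{spde}
\<X_t,\phi\>=\<\mu,\phi\>+\int_0^t\<X_s,\tfrac12\Delta\phi\>\td s
+\int_0^t\!\!\iint u_s(x)^{1/\alpha}\phi(x)z\,\tilde N(\td s,\td x,\td z),\quad\phi\in C_b^2 .
\end{equation}
\emph{Pathwise uniqueness} means that two solutions with the same filtration, the same $N$ and the same $\mu$ are indistinguishable. A \emph{strong solution} is one that is adapted to the completed filtration of $N$.

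\subsection*{Related literature}
For the heat equation on the line with Gaussian white noise, Mytnik \& Perkins (2011) proved pathwise uniqueness for H\"older coefficients of index above $3/4$. Mueller, Mytnik \& Perkins (2014) disproved it below $3/4$ for signed solutions, and Chen (2015) disproved it for super-Brownian motion with immigration. Li \& Sun (2026) recently obtained non-uniqueness for ordinary super-Brownian motion on the line; see also the preprint arXiv:2612.24333 on nonnegative solutions.

For \eqref{spde} with $d=1$, Yang \& Zhou (2017) proved pathwise uniqueness when $\alpha<\sqrt5-1$, and the preprint arXiv:2612.29204 announces a sharp threshold. We know these three preprints of 2026 only in part and use none of their results. We are not aware of an earlier result, in either direction, for \eqref{spde} with $d\ge2$.

Several of our tools are borrowed. Resampling a small part of the noise goes back to Benjamini, Kalai \& Schramm (1999) and to work of Tsirelson (see Tsirelson (2004)). The appearance of a one-dimensional Markov process on an exponential time scale at a critical dimension is familiar from Cox \& Griffeath (1986), Klenke (1997) and Dunlap \& Gu (2022). The effect of a potential above the Hardy constant was found by Baras \& Goldstein (1984). Small values of the density were related to a killed Ornstein--Uhlenbeck operator by Mueller, Mytnik \& Perkins (2017), for quadratic branching on the line.

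\subsection*{Contributions}
For every $d\ge2$ we find numbers
\[
\frac2{d+2}<\beta_1(d)\le\beta_2(d)<\frac2d
\]
such that pathwise uniqueness holds for $\beta<\beta_1$ and compactly supported $\mu$ (Theorem~\ref{thm:uniq}), and fails for $\beta>\beta_2$ and every $\mu\ne0$ (Theorem~\ref{thm:main}). The second statement is the main result. It needs neither immigration nor signed solutions. We do not decide the range between $\beta_1$ and $\beta_2$, and our proof gives no explicit value of $\beta_2$.

The proof of non-uniqueness runs as follows. We reveal each atom of $N$ with probability $\rho$ and measure the variance of $\sqrt{u_t(x)}$ that remains. It\^o's formula bounds this quantity from below in terms of the same quantity at smaller scales. As $\beta\uparrow2/d$, the bound becomes a linear inequality for a continuous-state branching process with potential $c_\beta x^{-\beta}$. The constant $c_\beta$ always exceeds the Hardy constant of that process. This prevents the remaining variance from taking a certain small value. It is continuous in $\rho$ and larger than that value at $\rho=0$, so it is still positive when all of the noise has been revealed.

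\subsection*{Contents}
Section~\ref{sec:prel} collects facts on stable integrals and on couplings of solutions. Uniqueness is proved in Section~\ref{sec:uniq} and non-uniqueness in Section~\ref{sec:non}; these two sections are independent of each other. Section~\ref{sec:ex} treats the plane. Two lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prel}
We write $p_t$ and $P_t$ for the kernel and the semigroup of $\frac12\Delta$, and $B(y,r)$ for an open ball. The positive constants $c,C$ may change from line to line.

\subsection{Stable integrals}
For predictable $H$ and $1\le p\le2$, the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{bdg}
\E\Big|\int H\,\td\tilde N\Big|^p\le C\,\E\iiint|H|^p\,\td s\,\td x\,\nu(\td z).
\end{equation}
For predictable $f=f(s,x)$ let $I(f)=\int fz\,\td\tilde N$ and $[f]=\E\iint|f|^\alpha\td s\,\td x$.

\begin{lemma}\label{lem:stable}
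Let $[f]<\infty$. For each $a>0$ we can write $I(f)=I'+I''$ with
\[
\E|I'|^2\le Ca^{1-\beta}[f],\qquad \E|I''|\le Ca^{-\beta}[f].
\]
In particular $\E|I(f)|\le C[f]^{1/\alpha}$. These constants do not depend on $\beta$. For $1<\theta<\alpha$ we also have $\E|I(f)|^\theta\le C_{\beta,\theta}[f]^{\theta/\alpha}$.
\end{lemma}
\begin{proof}
Split the integral according to whether $|f|z\le a$. Apply \eqref{bdg}, the homogeneity of $\nu$ and
\[
\int_0^az^2\nu(\td z)=\frac{\alpha\beta\,a^{1-\beta}}{\Gamma(2-\beta)},\qquad
\int_a^\infty z\,\nu(\td z)=\frac{\alpha\,a^{-\beta}}{\Gamma(1-\beta)}.
\]
In the same way $\E|I''|^\theta\le C_{\beta,\theta}a^{\theta-\alpha}[f]$. For the last two claims take $a=[f]^{1/\alpha}$.
\end{proof}

\subsection{The density}
We use the following facts (Mytnik (2002)). For each $\mu$ a solution exists on some filtered space. Every solution is a super-Brownian motion: for bounded measurable $\phi\ge0$,
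\begin{equation}\label{laplace}
\E[e^{-\<X_{s+t},\phi\>}\mid\F_s]=e^{-\<X_s,V_t\phi\>},\qquad
\E[\<X_{s+t},\phi\>\mid\F_s]=\<X_s,P_t\phi\>,
\end{equation}
where $v=V_t\phi$ is the mild solution of $\partial_tv=\frac12\Delta v-v^\alpha$, $v_0=\phi$.

Using time-dependent test functions in \eqref{spde} we get, for $s<t$,
\begin{equation}\label{mild}
P_{t-s}X_s(x)=P_tμ(x)+I\big(1_{[0,s]}\,p_{t-\cdot}(x-\cdot)\,u^{1/\alpha}\big).
\end{equation}
Since $p_t^\alpha\le(2\pi t)^{\gamma-1}p_t$, the integrand $f$ satisfies
\begin{equation}\label{bracket}
[f]\le C_\beta\, t^\gamma P_t\mu(x).
\end{equation}
Hence \eqref{mild} is a uniformly integrable nonnegative martingale in $s$.

From now on we take $u_t(x)=\liminf_nP_{1/n}X_{t-1/n}(x)$, replaced by $0$ where it is infinite. This field is predictable. For fixed $(t,x)$ it is a.s.\ the terminal value of \eqref{mild}. For fixed $t>0$ it is a.s.\ a density of $X_t$. Indeed, Fatou's lemma gives $\int\phi u_t\le\<X_t,\phi\>$ for $0\le\phi\in C_b^2$, and the two sides have the same mean.

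\subsection{Two solutions with partly common noise}
Let $(X,N)$ be a solution and $\rho\in[0,1]$. Keep each atom of $N$ with probability $\rho$, using coins independent of everything else, and call the result $N^0$. Let $(X,N)$ and $(X',N')$ be conditionally independent copies given $N^0$, and let $(\F_t)$ now be the filtration generated by $(X,N,X',N',N^0)$. We call this the \emph{$\rho$-coupling}. For $\rho=1$ it is the Yamada--Watanabe coupling; see Kurtz (2014).

\begin{lemma}\label{lem:double}
{\rm(i)} Both $(X,N)$ and $(X',N')$ are solutions in $(\F_t)$. The measures $N^0$, $N-N^0$ and $N'-N^0$ are $(\F_t)$-Poisson measures without common jump times. Their intensities are $\rho$, $1-\rho$ and $1-\rho$ times that of $N$.

{\rm(ii)} Fix $t$, shift time by $t$ and condition on $\F_t$. Then, almost surely, $(X,N,N^0)$ has the law of a solution started from $X_t$ together with its thinned noise, and likewise for $(X',N',N^0)$ and $X'_t$. The two are conditionally independent given the shifted $N^0$.
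\end{lemma}
\begin{proof}
Let $n_-,n_+$ be the parts of $N^0$ up to and after time $t$, and let $\xi_-,\xi_+$ be those of $(X,N)$. Since $n_+$ is independent of $(n_-,\xi_-)$, the law of one copy has the form
\[
\P(\td n_-)\,K_-(n_-,\td\xi_-)\;\P(\td n_+)\,K_+(n_-,\xi_-,n_+,\td\xi_+).
\]
The law of the coupling is obtained by taking each of the kernels $K_\pm$ twice. Given $\F_t$, the futures therefore have the law
\[
\P(\td n_+)\,K_+(n_-,\xi_-,n_+,\td\xi_+)\,K_+(n_-,\xi'_-,n_+,\td\xi'_+).
\]
This gives the conditional independence. It also shows that each future has the same law given $\F_t$ as given its own past. Under the latter law it solves \eqref{spde} from its position at time $t$, which proves (ii). For the same reason, martingales and compensators of each copy are unchanged in $(\F_t)$. The three measures in (i) are independent by construction, so they have no common jump times.
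\end{proof}

\section{Uniqueness}\label{sec:uniq}
Where the density is bounded below, the coefficient in \eqref{spde} is Lipschitz and the expected $L^1$-distance of two solutions does not grow. We show that, under a spectral condition, too little mass lies near the remaining region to affect this.

\subsection{Formulation}
Let $\mathcal L=\frac12\Delta+\frac12x\cdot\nabla$. By Brezis, Peletier \& Terman (1986), for $0<\beta<2/d$ there is a unique positive radial $F\in C^2(\R^d)$ with
\[
\mathcal LF+\beta^{-1}F=F^\alpha,\qquad |x|^{2/\beta}F(x)\to0\quad(|x|\to\infty),
\]
and it satisfies $F(x)=O(|x|^{2/\beta-d}e^{-|x|^2/2})$ at infinity. With $\pi$ the standard Gaussian measure, set
\begin{equation}\label{Lambda}
\Lambda(\beta)=\inf\Big\{\int\big(\tfrac12|\nabla\phi|^2+\alpha F^\beta\phi^2\big)\td\pi:\ \phi\in H^1(\pi),\ \int\phi^2\td\pi=1\Big\}.
\end{equation}

\begin{theorem}\label{thm:uniq}
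Suppose $\Lambda(\beta_*)>1$. Then, for all $\beta$ in a neighbourhood of $\beta_*$, pathwise uniqueness holds for every compactly supported $\mu$. In particular, there is $\beta_1(d)>2/(d+2)$ such that this is the case for all $\beta<\beta_1(d)$.
\end{theorem}

\subsection{Two estimates}
Fix $0<t_0<T$ and a compactly supported $\mu$. For small $\epsilon,r>0$ put
\[
m=r^{2/\beta-\epsilon},\qquad R=r^{1-\epsilon}.
\]

\begin{lemma}\label{lem:low}
If $\Lambda(\beta_*)>1$ and $\beta$ is close to $\beta_*$, there is $\epsilon\in(0,1)$ such that, for small $r$ and $t\ge t_0/2$,
\[
r^{-d}\int\E\big[X_t(B(y,3R));\ X_t(B(y,r))\le m\big]\td y\le Cr^{2+\epsilon}.
\]
\end{lemma}
\begin{proof}
Fix $\lambda\in(1,\Lambda(\beta_*))$ and first take $\beta=\beta_*$. Let $J(x)=e^{-|x|^2/4}$ and $G=((1-a)F-a'J)_+$, which has compact support. On $\{G>0\}$,
\[
\mathcal LG+\beta^{-1}G-G^\alpha\ge\big((1-a)-(1-a)^\alpha\big)F^\alpha+a'J\Big(\frac{|x|^2}8+\frac d4-\frac1\beta\Big).
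\]
Choose $a>0$ small and then $a'>0$ small. The right side is then positive everywhere, and $G$ is uniformly close to $F$. So, for some $\delta>0$:
\begin{itemize}
\item[(a)] $\mathcal LG+\beta^{-1}G-G^\alpha\ge\delta G$ in the sense of distributions;
\item[(b)] the infimum in \eqref{Lambda}, with $G$ in place of $F$, exceeds $\lambda$.
\end{itemize}
After halving $\delta$, both properties hold for the same $G$ and all $\beta$ near $\beta_*$. Fix such a $\beta$.

Let $v_t=V_t(m^{-1}1_{B(0,r)})$. Since $v\le1/m$ and $m^{-\beta}r^2\le1$,
\[
v_{r^2}\ge e^{-1}m^{-1}P_{r^2}1_{B(0,r)}\ge cr^{\epsilon}r^{-2/\beta}G(\cdot/r).
\]
By (a), the function $\min\{1,cr^\epsilon(t/r^2)^\delta\}\,t^{-1/\beta}G(x/\sqrt t)$ is a subsolution of the equation for $v$. By comparison,
\[
v_t(x)\ge t^{-1/\beta}G(x/\sqrt t)\qquad\text{for }t\ge t_1:=r^{2-(2+2/\delta)\epsilon}.
\]
Let $z$ solve $\partial_tz=\frac12\Delta z-\alpha v^\beta z$ with $z_0=1_{B(0,3R)}$. Differentiating \eqref{laplace} gives
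\[
\E\big[X_t(B(y,3R))\,e^{-X_t(B(y,r))/m}\big]\le\<\mu,z_t(\cdot-y)\>.
\]
The quantity in the lemma is therefore at most $Cr^{-d}\int z_t$.

As $t_1\ge R^2$, we have $z_{t_1}(x)\le Ce^{-|x|^2/(3t_1)}$. Write
\[
z_t(\sqrt t\,x)=t^{-d/2}e^{-|x|^2/2}f_s(x),\qquad s=\log(t/t_1).
\]
Then $\|f_0\|_{L^2(\pi)}\le Ct_1^{d/2}$. Moreover $f$ evolves under $\frac12\Delta-\frac12x\cdot\nabla$ with a killing rate of at least $\alpha G^\beta$. By (b), $\|f_s\|_{L^2(\pi)}\le Ce^{-\lambda s}t_1^{d/2}$. Hence $\int z_t\le Ct_1^{d/2+\lambda}$ for $t\ge t_0/2$. Since $\lambda>1$, the claim follows for small $\epsilon$.
\end{proof}

Let $X,X'$ be two solutions with the same noise and the same $\mu$. Put $w=u-u'$ and $U=X+X'$. For $t\in[t_0,T]$ define the $\F_{t-r^2}$-measurable sets
\[
\mathcal Z=\{y:U_{t-r^2}(B(y,2r))\le m\},\qquad \mathcal G=\{x:\dist(x,\mathcal Z)>R\}.
\]
The next estimate is proved in Appendix~\ref{app:step}.

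\begin{lemma}\label{lem:step}
For each $\epsilon\in(0,1)$ there is $C$ such that, for small $r$ and $t\in[t_0,T]$,
\[
\E\int_{\mathcal G}|w_{t+r^2}|\le\E\|w_t\|_1+Cr^3 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
By \eqref{laplace} and the Gaussian tail of $p_{2r^2}$,
\[
\E\,U_{t+r^2}(\mathcal G^c)\le\E\,U_{t-r^2}(\{\dist(\cdot,\mathcal Z)\le2R\})+Cr^3 .
\]
Suppose $y_0\in\mathcal Z$ and $|x-y_0|\le2R$. Then every $y\in B(y_0,r)$ satisfies $x\in B(y,3R)$ and $U_{t-r^2}(B(y,r))\le m$. So Lemma~\ref{lem:low}, applied to $X$ and to $X'$, bounds the right side by $Cr^{2+\epsilon}$. With Lemma~\ref{lem:step} we obtain
\[
\E\|w_{t+r^2}\|_1\le\E\|w_t\|_1+Cr^{2+\epsilon}.
\]
Take $r^2=(T-t_0)/n$, sum over the $n$ steps and let $n\to\infty$. This gives $\E\|w_T\|_1\le\E\|w_{t_0}\|_1$. By Lemma~\ref{lem:stable} and \eqref{bracket},
\[
\E\|w_{t_0}\|_1\le Ct_0^{\gamma/\alpha}\int(P_{t_0}\mu)^{1/\alpha}\longrightarrow0\qquad(t_0\to0).
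\]
Thus $X_T=X'_T$ a.s.\ for each $T$, and right-continuity gives uniqueness.

For the last assertion, note that $h=Fe^{|x|^2/2}$ is a positive solution of
\[
\tfrac12\Delta h-\tfrac12x\cdot\nabla h-F^\beta h=-(\gamma/\beta)h .
\]
The substitution $\phi=h\tilde\phi$ gives $\int(\frac12|\nabla\phi|^2+F^\beta\phi^2)\td\pi\ge(\gamma/\beta)\int\phi^2\td\pi$, first for compactly supported $\phi$ and then on $H^1(\pi)$. The infimum in \eqref{Lambda} is attained, because $H^1(\pi)$ embeds compactly in $L^2(\pi)$. Since $\alpha>1$ and $F>0$, we conclude that $\Lambda(\beta)>\gamma/\beta$. Finally, $\gamma/\beta\ge1$ for all $\beta\le2/(d+2)$.
\end{proof}

\section{Non-uniqueness}\label{sec:non}

\begin{theorem}\label{thm:main}
For each $d\ge2$ there is $\beta_2(d)<2/d$ with the following property. If $\beta_2(d)<\beta<2/d$ and $\mu\neq0$, then no solution of \eqref{spde} is measurable with respect to its noise. Moreover, there are two solutions with the same noise and the same $\mu$ that differ with positive probability.
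\end{theorem}

We first reduce the theorem to an estimate at unit scale. Multiplying $X$ by $b^{1/\beta}$ replaces the coefficient $u^{1/\alpha}$ by $(bu)^{1/\alpha}$ and does not affect the theorem. Throughout this section we use this form of \eqref{spde} and \eqref{mild}, with $b=\gamma(2\pi)^{d\beta/2}\alpha^{d/2}$. Then
\begin{equation}\label{kernel}
b\,p_\tau^\alpha=\gamma\tau^{\gamma-1}p_{\tau/\alpha}.
\end{equation}
For a solution and its thinned noise $N^0$ define
\[
S_\rho(t,x)=\E\Var\big(\sqrt{u_t(x)}\,\big|\,N^0\big).
\]
In the $\rho$-coupling,
\begin{equation}\label{Sform}
S_\rho(t,x)=\tfrac12\E\big(\sqrt{u_t(x)}-\sqrt{u'_t(x)}\big)^2=P_t\mu(x)-\E\sqrt{u_t(x)u'_t(x)}.
\end{equation}
Call $\mu$ \emph{flat} if $P_2\mu(0)\le2P_1\mu(0)$.

For $\tau>0$ and $q=\tau^\gamma$, the field $q^{-1/\beta}u_{\tau t}(y+\sqrt\tau x)$ is again the density of a solution. Its noise is the image of $N$ under
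\[
(t,x,z)\mapsto\big(t/\tau,\ (x-y)/\sqrt\tau,\ \tau^{-(1+d/2)/\alpha}z\big).
\]
Consequently, if $S_\rho(1,0)\ge\eta\, g(P_1\mu(0))$ for all solutions with flat initial measure, then every solution satisfies
\begin{equation}\label{scaling}
S_\rho(\tau,y)\ge\eta\,q^{1/\beta}g\big(q^{-1/\beta}P_\tau\mu(y)\big)\quad\text{whenever }P_{2\tau}\mu(y)\le2P_\tau\mu(y).
\end{equation}

\begin{proposition}\label{prop:unit}
There are a non-zero function $g\ge0$ in $C_c((0,\infty))$ and $\eta_1>0$ such that, for all $\beta$ sufficiently close to $2/d$, every solution with flat initial measure satisfies $S_1(1,0)\ge\eta_1g(P_1\mu(0))$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\gamma\le\beta$. Choose $x_0$ with $g(x_0)>0$. By the differentiation theorem for measures, there is $y$ with $\liminf_{\tau\to0}P_\tau\mu(y)>0$. The continuous function $\tau^{-\gamma/\beta}P_\tau\mu(y)$ then tends to $\infty$ as $\tau\to0$ and to $0$ as $\tau\to\infty$. Let $\tau$ be the last time at which it equals $x_0$. Then
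\[
P_{2\tau}\mu(y)\le2^{\gamma/\beta}P_\tau\mu(y)\le2P_\tau\mu(y),
\]
and \eqref{scaling} gives $S_1(\tau,y)>0$. So $u_\tau(y)$ is not a function of $N$. By Lemma~\ref{lem:double} and \eqref{Sform}, the $1$-coupling provides the two solutions.
\end{proof}

The rest of the section proves Proposition~\ref{prop:unit}.

\subsection{The Hellinger inequality}
Consider a $\rho$-coupling. For $q\in(0,1)$ put
\[
\tau=q^{1/\gamma},\qquad Z_q=P_\tau X_{1-\tau}(0),\qquad Z_0=u_1(0),
\]
and define $Z'_q$ likewise. These are martingales as $q$ decreases from $1$ to $0$. For fixed $q$, let $y$ be a random point with density $p_{\tau/\alpha}$, independent of everything else. Expectations include the average over $y$. Set
\[
T(q)=\E\bigg[\sqrt{Z_qZ'_q}\bigg(\frac{\sqrt{u_{1-\tau}(y)}}{Z_q^{\alpha/2}}-\frac{\sqrt{u'_{1-\tau}(y)}}{(Z'_q)^{\alpha/2}}\bigg)^2;\ Z_qZ'_q>0\bigg].
\]
Two integrations by parts and the beta integral give
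\begin{equation}\label{psi}
\psi(a):=\int\big((1+z)^a-1-az\big)\nu(\td z)=-a\,\frac{\Gamma(1-a+\beta)}{\Gamma(1-a)},\qquad0<a<1.
\end{equation}
In particular
\[
c_\beta:=\int(\sqrt{1+z}-1)^2\nu(\td z)=-2\psi(\tfrac12)=\frac{\Gamma(\frac12+\beta)}{\Gamma(\frac12)}.
\]

\begin{lemma}\label{lem:hell}
We have
\[
S_\rho(1,0)\ge\frac{c_\beta}2\int_0^1T(q)\,\td q
\qquad\text{and}\qquad
\E\big(\sqrt{Z_q}-\sqrt{Z'_q}\big)^2\le2S_\rho(1,0).
\]
\end{lemma}
\begin{proof}
By concavity $\sqrt{ZZ'}$ is a supermartingale. Together with \eqref{Sform} this gives the second claim.

An atom of $N$ at $(1-\tau,x,z)$ multiplies $Z$ by $1+zA$, where $A=(bu_{1-\tau}(x))^{1/\alpha}p_\tau(x)/Z$ and $Z$ is taken just before the jump. Define $A'$ likewise, and let $f_A(z)=\sqrt{1+zA}-1$. By Lemma~\ref{lem:double}(i) and It\^o's formula, as long as $ZZ'>0$ the drift of $\sqrt{ZZ'}$ per unit of the original time is
\[
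-\frac12\sqrt{ZZ'}\int\Big(\rho\|f_A-f_{A'}\|^2+(1-\rho)\big(\|f_A\|^2+\|f_{A'}\|^2\big)\Big)\td x ,
\]
with norms in $L^2(\nu)$. By homogeneity $\|f_A\|^2=c_\beta A^\alpha$. So the integrand is at least
\[
(\|f_A\|-\|f_{A'}\|)^2=c_\beta\,b\,p_\tau(x)^\alpha\bigg(\frac{\sqrt{u_{1-\tau}(x)}}{Z^{\alpha/2}}-\frac{\sqrt{u'_{1-\tau}(x)}}{(Z')^{\alpha/2}}\bigg)^2 .
\]
Stop when $Z$ or $Z'$ leaves $(1/k,k)$. By the supermartingale property and \eqref{Sform}, the expected decrease of $\sqrt{ZZ'}$ up to that time is at most $S_\rho(1,0)$. Let $k\to\infty$, recalling that a nonnegative martingale is absorbed at zero. The first claim now follows from \eqref{kernel} and $\td q=\gamma\tau^{\gamma-1}\td\tau$.
\end{proof}

\subsection{The critical limit}
Let $\beta_0=2/d\in(0,1]$. Let $\zeta$ be the continuous-state branching process with mechanism $\lambda^{1+\beta_0}$, so that
\begin{equation}\label{csbp}
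\E_xe^{-\lambda\zeta_t}=\exp\big(-x(\lambda^{-\beta_0}+\beta_0t)^{-1/\beta_0}\big).
\end{equation}
In the next lemma, limits are taken along any sequence of solutions for which $\beta\to\beta_0$, $\mu$ is flat and $P_1\mu(0)\to x\in(0,\infty)$. Then $\gamma\to0$, and $\tau\to0$ for each fixed $q\in(0,1)$. Since $p_t\le2^dp_2$ for $\frac12\le t\le2$,
\begin{equation}\label{meanbound}
P_t\mu(0)\le C\qquad(\tfrac12\le t\le2).
\end{equation}

\begin{lemma}\label{lem:limit}
{\rm(i)} For fixed $q\in(0,1)$, each of
\[
Y=P_\tau X_{1-2\tau}(y),\qquad\hat Y=P_{2\tau}X_{1-2\tau}(y),\qquad\check Z_q=P_{\tau/\alpha}X_{1-\tau}(0)
\]
differs from $Z_q$ by a quantity that tends to $0$ in $L^1$.

{\rm(ii)} For fixed $q\in(0,1)$, the variables $u_{1-\tau}(y)$ are uniformly integrable.

{\rm(iii)} For fixed $q\in[0,1)$, $Z_q$ converges in law to $\zeta_{1-q}$ under $\P_x$.
\end{lemma}
\begin{proof}
(i) All four variables have the form $W=P_{\theta'\tau}X_{1-\theta\tau}(y')$ with $\theta\in\{1,2\}$, $\theta'\in[\frac12,2]$ and $y'\in\{0,y\}$. Fix $K\ge4$ and let
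\[
W_K=P_{(K-\theta+\theta')\tau}X_{1-K\tau}(y').
\]
Given $y$, \eqref{mild} shows that $W-W_K=I(f)$, where $f$ involves the kernels $p_s$ with $\tau/2\le s\le(K+1)\tau$. By \eqref{kernel} and \eqref{meanbound}, for small $\tau$,
\[
[f]\le C\int_{\tau/2}^{(K+1)\tau}\gamma s^{\gamma-1}\td s\le C\gamma\log(2K+2).
\]
So $\E|W-W_K|\to0$ by Lemma~\ref{lem:stable}.

Next, the bounds $|\nabla p_s|\le Cs^{-1/2}p_{2s}$ and $|\partial_sp_s|\le Cs^{-1}p_{2s}$ give, pointwise,
\[
\E\big|p_{(K-\theta+\theta')\tau}(\cdot-y')-p_{K\tau}\big|\le CK^{-1/2}p_{4K\tau}.
\]
Hence $\E|W_K-P_{K\tau}X_{1-K\tau}(0)|\le CK^{-1/2}P_{1+3K\tau}\mu(0)$. In the limit, all four variables are thus within $CK^{-1/2}$ in $L^1$ of the same variable. Let $K\to\infty$.

(ii) By \eqref{mild}, $u_{1-\tau}(y)=P_{1-\tau}\mu(y)+I(f)$, where
\[
[f]=\int_0^{1-\tau}\gamma s^{\gamma-1}P_{1-(s+\tau)\beta/\alpha}\mu(0)\,\td s\le C.
\]
The decomposition in Lemma~\ref{lem:stable}, with $a$ large, shows that the variables $I(f)$ are uniformly integrable. By (i), $P_{1-\tau}\mu(y)=\E[Y\mid y]$ tends to $x$ in $L^1$.

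(iii) Fix $q_0\in[0,1)$ and $\lambda>0$, and let $\vartheta(q)=(\lambda^{-\beta}+\beta(q-q_0))^{-1/\beta}$. By \eqref{kernel}, the jumps of $Z$ have compensator $\check Z_q\,\td q\,\nu(\td z)$. Since $\vartheta'=-\vartheta^\alpha$, It\^o's formula for $e^{-\vartheta(q)Z_q}$ gives
\[
\big|\E e^{-\lambda Z_{q_0}}-e^{-\vartheta(1)P_1\mu(0)}\big|\le\lambda^\alpha\int_{q_0}^1\E|\check Z_q-Z_q|\,\td q .
\]
The integrand is bounded by \eqref{meanbound} and tends to $0$ by (i). Now compare with \eqref{csbp}.
\end{proof}

For $g\in C_c((0,\infty))$ put $g_q(x)=q^{1/\beta_0}g(q^{-1/\beta_0}x)$ and
\[
\mathcal Kg(x)=c_{\beta_0}\int_0^1\E_x\big[\zeta_{1-q}^{-\beta_0}\,g_q(\zeta_{1-q})\big]\td q .
\]
The expression in brackets is read as $0$ when $\zeta_{1-q}=0$, and $c_1=\frac12$. The following lemma is proved in Appendix~\ref{app:hardy}.

\begin{lemma}\label{lem:hardy}
There are a non-zero function $g\ge0$ in $C_c((0,\infty))$ and $\delta_0>0$ such that $\mathcal Kg\ge g+\delta_0$ on $\supp g$.
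\end{lemma}

\subsection{Continuity argument}
Fix $g$ as in Lemma~\ref{lem:hardy}, and define
\[
\eta_\beta(\rho)=\inf\frac{S_\rho(1,0)}{g(P_1\mu(0))},
\]
where the infimum is over all solutions with $\mu$ flat and $g(P_1\mu(0))>0$. Thus \eqref{scaling} holds with $\eta=\eta_\beta(\rho)$.

\begin{lemma}\label{lem:renorm}
There is $C_0$, depending only on $d$ and $g$, with the following property. Take a sequence as in Lemma~\ref{lem:limit}, together with values of $\rho$ such that $\eta_\beta(\rho)\ge\eta>0$ and $S_\rho(1,0)\to S$. Then
\[
S\ge\eta\big(\mathcal Kg(x)-C_0\sqrt S\big).
\]
\end{lemma}
\begin{proof}
Fix $q\in(0,1)$, and write $u,u',Z,Z'$ for $u_{1-\tau}(y),u'_{1-\tau}(y),Z_q,Z'_q$. Choose a smooth $k:(0,\infty)\to[0,1]$ with compact support and $k=1$ on $\supp g$. Put
\[
a_q(z,z')=k(q^{-1/\beta_0}z)\,k(q^{-1/\beta_0}z')\,(zz')^{1/4}z^{-\alpha/2}.
\]
Then $T(q)\ge\E(a_q(Z,Z')\sqrt u-a_q(Z',Z)\sqrt{u'})^2$. The functions $a_q$ are bounded and Lipschitz, uniformly along the sequence. By Lemma~\ref{lem:limit}(i) and (ii), applied to both copies, we may replace $(Z,Z')$ by $(Y,Y')$:
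\[
T(q)\ge\E\big(a_q(Y,Y')\sqrt u-a_q(Y',Y)\sqrt{u'}\big)^2-o(1).
\]

Condition on $y$ and $\F_{1-2\tau}$, which fixes $Y,Y',\hat Y,\hat Y'$. By Lemma~\ref{lem:double}(ii), $u$ and $u'$ are then independent given the future of $N^0$. The mean square of the difference is therefore at least the sum of the two expected conditional variances. To each of these we apply \eqref{scaling}, for the solution started from $X_{1-2\tau}$ or $X'_{1-2\tau}$. By symmetry of the two copies,
\[
T(q)\ge2\eta\,\E\big[a_q(Y,Y')^2\,q^{1/\beta}g(q^{-1/\beta}Y);\ \hat Y\le2Y\big]-o(1).
\]
The integrand is bounded, and it vanishes unless $Y$ is bounded away from $0$. By Lemma~\ref{lem:limit}(i) we may drop the restriction $\hat Y\le2Y$ and return to $(Z,Z')$. Replacing $\beta$ by its limit, we get
\[
T(q)\ge2\eta\,q^{1/\beta_0-1}\,\E\,\Psi(q^{-1/\beta_0}Z,q^{-1/\beta_0}Z')-o(1),
\]
where
\[
\Psi(z,z')=k(z')^2\sqrt{z'}\,z^{-\frac12-\beta_0}g(z)\ge z^{-\beta_0}g(z)-C|\sqrt z-\sqrt{z'}| .
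\]
The last inequality holds because $\Psi$ is Lipschitz in $\sqrt{z'}$ and $k=1$ on $\supp g$. Lemma~\ref{lem:limit}(iii) and the second part of Lemma~\ref{lem:hell} now give
\[
\liminf T(q)\ge2\eta\Big(\E_x\big[\zeta_{1-q}^{-\beta_0}g_q(\zeta_{1-q})\big]-Cq^{1/(2\beta_0)-1}\sqrt{2S}\Big).
\]
Since $T\ge0$, the claim follows from Fatou's lemma and the first part of Lemma~\ref{lem:hell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
Let $f_n$ be the projection of $\E[\sqrt{u_1(0)}\mid N]$ on the $n$-th Poisson chaos. By Mehler's formula for thinning (Last \& Penrose (2017), Chapter 20),
\begin{equation}\label{mehler}
S_\rho(1,0)=P_1\mu(0)-\sum_{n\ge0}\rho^n\,\E f_n^2 .
\end{equation}
So $\eta_\beta$ is nonnegative, concave and nonincreasing on $[0,1]$. It is therefore continuous on $[0,1)$.

For $\rho=0$ we have $S_0(1,0)=\Var\sqrt{Z_0}$. The variance is lower semicontinuous under convergence in law, so Lemma~\ref{lem:limit}(iii) gives
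\[
\liminf_{\beta\uparrow\beta_0}\eta_\beta(0)\ge\eta_0:=\|g\|_\infty^{-1}\min_{x\in\supp g}\Var_x\sqrt{\zeta_1}>0 .
\]
Fix $\eta_1\in(0,\eta_0)$ such that $C_0\sqrt{\eta_1\|g\|_\infty}<\delta_0$.

Suppose that $\inf_{\rho<1}\eta_\beta(\rho)<\eta_1$ along a sequence $\beta\uparrow\beta_0$. By the intermediate value theorem, for all but finitely many of these $\beta$ there is $\rho$ with $\eta_\beta(\rho)=\eta_1$. Choose solutions that attain this infimum up to $o(1)$. Along a subsequence, $P_1\mu(0)\to x\in\supp g$ and $S_\rho(1,0)\to\eta_1g(x)$. Lemma~\ref{lem:renorm} then gives
\[
g(x)\ge\mathcal Kg(x)-C_0\sqrt{\eta_1\|g\|_\infty}>\mathcal Kg(x)-\delta_0,
\]
which contradicts Lemma~\ref{lem:hardy}.

Hence, for $\beta$ close to $\beta_0$, every solution with flat $\mu$ satisfies $S_\rho(1,0)\ge\eta_1g(P_1\mu(0))$ for all $\rho<1$. By \eqref{mehler} we may let $\rho\uparrow1$.
\end{proof}

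\section{Example}\label{sec:ex}
In the plane, \eqref{spde} is solvable for every $\alpha\in(1,2)$. Theorem~\ref{thm:uniq} gives pathwise uniqueness for $\alpha\le3/2$ and somewhat beyond. Theorem~\ref{thm:main} gives non-uniqueness for $\alpha$ near $2$.

Here $\zeta$ is the Feller diffusion with generator $x\partial_x^2$. This operator maps $x^a$ to $-a(1-a)x^{a-1}$, so its Hardy constant for the potential $1/x$ is $\frac14$. The potential produced by Lemma~\ref{lem:hell} is $1/(2x)$, which is twice the critical one.

Take $\mu=\delta_0$, in the normalisation of Section~\ref{sec:non}. Then $P_{2\tau}\mu(0)=\frac12P_\tau\mu(0)$ and $\tau^{-\gamma/\beta}P_\tau\mu(0)=\tau^{-1/\beta}/(2\pi)$. Let $g(x_0)>0$ and $\tau=(2\pi x_0)^{-\beta}$. By \eqref{Sform} and \eqref{scaling}, for $\alpha$ near $2$ there are two solutions with the same noise such that
\[
\E\big(\sqrt{u_\tau(0)}-\sqrt{u'_\tau(0)}\big)^2\ge\frac{2\eta_1g(x_0)}{x_0}\,\E\,u_\tau(0).
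\]
The constant does not depend on $\alpha$. So the discrepancy stays comparable to the density itself as $\alpha\uparrow2$.

\appendix
\section{Proof of Lemma~\ref{lem:step}}\label{app:step}
Throughout, $s\in[t,t+r^2]$. A quantity is called \emph{negligible} if it is $O(r^n)$ for every $n$, uniformly in $s$ and $t$. Put
\[
a=r^{2/\beta-d-\epsilon/2},\quad Q=a^{-\beta/\alpha},\quad B=B(0,1/r),\quad\omega(x)=e^{-\dist(x,\mathcal G)/r},
\]
with $\omega=0$ if $\mathcal G$ is empty. Note that
\begin{equation}\label{weak}
Q^\alpha r^{2-d\beta}=a^{-\beta}r^{2-d\beta}=r^{\beta\epsilon/2}.
\end{equation}
Write $D=u^{1/\alpha}-(u')^{1/\alpha}=\Theta w$, where $0\le\Theta\le(u\vee u')^{-\beta/\alpha}$ and $\Theta=0$ on $\{w=0\}$. By Lemma~\ref{lem:stable} and \eqref{bracket},
\begin{equation}\label{Dmom}
\E|D_s(x)|^p\le C_pe^{-c|x|^2}\qquad(1\le p<\alpha^2).
\end{equation}

\emph{Small densities are unlikely near $\mathcal G$.} Let $\theta=s-t+r^2$ and $0<\theta'<\theta$. Since $V_\cdot\phi\le P_\cdot\phi$, the Feynman--Kac formula and \eqref{weak} give
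\[
V_{\theta-\theta'}(p_{\theta'}/a)\ge a^{-1}p_\theta\exp\Big(-a^{-\beta}\int_0^\theta(2\pi s')^{-d\beta/2}\td s'\Big)\ge\frac{p_\theta}{2a}.
\]
If $y\notin\mathcal Z$, one of the two solutions, say $X$, gives mass at least $m/2$ to $B(y,2r)$ at time $t-r^2$. Use \eqref{laplace}, let $\theta'\to0$ and apply Markov's inequality. This gives
\[
\P(u_s(y)<a\mid\F_{t-r^2})\le\exp(1-cmr^{-d}/a)=\exp(1-cr^{-\epsilon/2}).
\]
If $y\in\mathcal Z$, then $\omega(y)\le\exp(-r^{-\epsilon})$. Hence
\begin{equation}\label{rare}
\E\int_B\omega\,1_{\{u_s\vee u'_s<a\}}\quad\text{is negligible.}
\end{equation}

\emph{A linear equation with finitely many jumps.} Let $K=r^{-n}$ and $\iota\in(0,1)$, to be chosen below. Split $\R^d\times(0,\infty)$ into
\[
E_0=B\times(\iota,K],\qquad E_1=\R^d\times(K,\infty),
\]
and the remainder $E_2$. Define
\[
(\mathcal I_jf)_s(x)=\int_{(t,s)\times E_j}p_{s-s'}(x-y)f_{s'}(y)z\,\tilde N(\td s',\td y,\td z).
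\]
Then $w_s=P_{s-t}w_t+\sum_j(\mathcal I_jD)_s$. By \eqref{bdg} and \eqref{Dmom}, the field $h=\mathcal I_1D$ satisfies
\begin{equation}\label{big}
\E\|h_s\|_1\le CK^{-\beta}.
\end{equation}
Let $\tilde\Theta=\Theta$ on the predictable set $\{u\vee u'\ge a,\ |h|\le K^{-\beta/2}\}$ and $\tilde\Theta=0$ elsewhere. Then $0\le\tilde\Theta\le Q$.

The equation $\tilde w_s=P_{s-t}w_t+(\mathcal I_0(\tilde\Theta\tilde w))_s$ involves finitely many atoms and can be solved path by path. Between atoms it is a heat equation with a bounded potential. An atom $(s,y,z)$ adds the mass $z\tilde\Theta_s(y)\tilde w_{s-}(y)$ at $y$. Both operations preserve positivity. So $|\tilde w|$ is dominated by the solution started from $|w_t|$, whose total mass is a nonnegative local martingale. Therefore
\begin{equation}\label{contr}
\E\|\tilde w_{t+r^2}\|_1\le\E\|w_t\|_1 .
\end{equation}

\emph{The error.} The field $e=w-h-\tilde w$ satisfies
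\[
e=\mathcal I_0(\tilde\Theta e+D^*)+\mathcal I_2D,\qquad D^*:=D-\tilde\Theta(w-h).
\]
On the set used to define $\tilde\Theta$ we have $|D^*|\le QK^{-\beta/2}$. Elsewhere $D^*=D$. Fix $p_0$ with $\alpha<p_0<\min\{\alpha^2,1+2/d\}$. By H\"older's inequality, \eqref{Dmom}, \eqref{rare} and \eqref{big},
\[
\E\int_B\omega|D^*_s|^p\le Cr^{-C_1}K^{-c_1'}+\text{negligible}\qquad(\alpha<p\le p_0),
\]
where the exponents $C_1,c_1'>0$ do not depend on $p$ or $n$.

Let $\kappa=d(p-1)/2<1$. For $\theta\le r^2$ we have $\int\omega(x)p_\theta(x-y)^p\td x\le C\theta^{-\kappa}\omega(y)$. Since $\omega$ is $\F_t$-measurable, \eqref{bdg} and \eqref{Dmom} show that $f(s)=\E\int\omega|e_s|^p$ satisfies
\begin{multline}\label{volterra}
f(s)\le C_p\int_t^s(s-s')^{-\kappa}\Big\{K^{p-\alpha}\big(Q^pf(s')+r^{-C_1}K^{-c_1'}+\text{negligible}\big)\\+\iota^{p-\alpha}\Big\}\td s'.
\end{multline}
We now choose the parameters, in this order.
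\begin{itemize}
\item Take $n$ so large that $r^{-C_1}K^{-c_1'}\le r^{2d+8}$ and $K^{-\beta}\le r^3$.
\item Take $p$ so close to $\alpha$ that $K^{p-\alpha}\le1/r$ and $K^{p-\alpha}Q^pr^{2-2\kappa}\le r^{\beta\epsilon/4}$. This is possible by \eqref{weak}.
\item Take $\iota$ with $\iota^{p-\alpha}=r^{2d+7}$.
\end{itemize}
For small $r$, the kernel acting on $f$ in \eqref{volterra} then has mass at most $\frac12$. If $f$ is integrable, iteration gives $f\le Cr^{2d+7}$, because the iterated kernels tend to $0$ uniformly.

To remove the integrability assumption, stop when $\int_t^s\|e_{s'}\|_p^p\,\td s'$ reaches $k$, apply the same argument, and let $k\to\infty$. This integral is a.s.\ finite. Indeed, $(\mathcal I_0+\mathcal I_2)D$ is $p$-integrable by \eqref{bdg} and \eqref{Dmom}, and the other terms of $e$ are bounded by finitely many heat flows of finite measures.

Finally, $\omega=1$ on $\mathcal G$, so
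\[
\E\int_{\mathcal G\cap B}|e_{t+r^2}|\le Cr^{-d}f(t+r^2)^{1/p}\le Cr^3 .
\]
Also $\E\,U_{t+r^2}(B^c)$ is negligible. Together with \eqref{big} and \eqref{contr}, this proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:hardy}}\label{app:hardy}
In this appendix $\beta=\beta_0\in(0,1]$. The generator of $\zeta$ is
\[
\mathcal Af(x)=x\int\big(f(x+z)-f(x)-zf'(x)\big)\nu(\td z)\quad\text{if }\beta<1,
\]
and $\mathcal Af=xf''$ if $\beta=1$. In both cases $\mathcal Ax^a=\psi(a)x^{a-\beta}$, with $\psi$ given by the right side of \eqref{psi}. The function $\psi$ is negative on $(0,1)$ and tends to $0$ at both ends. Let $a\in(0,1)$ be a minimiser and put $H=-\psi(a)$.

\emph{The constant $c_\beta$ exceeds $H$.} Let $\varrho(v)=\Gamma(v+\beta)/\Gamma(v)$. Then $c_\beta=\varrho(\frac12)$ and $H=(1-v)\varrho(v)$ with $v=1-a$. Since $\log\Gamma$ is convex, $\varrho(v)$ is nondecreasing and $\varrho(v)/v$ is nonincreasing. If $v\le\frac12$, this gives $H<\varrho(v)\le c_\beta$. If $v>\frac12$, it gives $H\le2v(1-v)c_\beta\le c_\beta/2$. Fix $\delta>0$ with $H+\delta<c_\beta$.

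\emph{A compactly supported subsolution.} Since $\psi'(a)=0$, for $g(x)=x^a\phi(\log x)$ we have
\[
\mathcal Ag(x)=x^{a-\beta}(\mathcal J\phi-H\phi)(\log x),\qquad
\mathcal J\phi(y)=\int\frac{\phi(y+\ell)-\phi(y)-\ell\phi'(y)}{\ell^2}M(\td\ell).
\]
For $\beta<1$, $M$ is the image of $(1+z)^a\log^2(1+z)\nu(\td z)$ under $z\mapsto\log(1+z)$. For $\beta=1$, $M=2\delta_0$ and the integrand at $\ell=0$ is read as $\frac12\phi''(y)$. In both cases $M$ has finite mass $|M|$, and $M([0,\ell])\ge c\ell$ for $\ell\le1$.

Let $W(y)=1-y^2$ and $\chi=W_+^2$. If $W=W(y)>0$ and $\tilde W=W(y+\ell)$, then
\[
\chi(y+\ell)-\chi(y)-\ell\chi'(y)=\big[\tilde W_+^2-W^2-2W(\tilde W-W)\big]-2W\ell^2 .
\]
The bracket is nonnegative by convexity. If $W\le\frac34$ and $0\le\ell\le W/4$, then $\tilde W>0$ and the bracket equals $\ell^2(2y+\ell)^2\ge\ell^2/2$.

Take $\phi(y)=\chi((y-y_0)/A)$ with $A\ge1$, and from now on evaluate $W$ at $(y-y_0)/A$. Where $W>0$,
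\[
\mathcal J\phi\ge A^{-2}\Big(\tfrac12M([0,AW/4])\,1_{\{W\le3/4\}}-2|M|W\Big).
\]
We claim that, for large $A$,
\begin{equation}\label{Jbound}
\mathcal J\phi+\delta\phi\ge A^{-2}|M|\,W_+ .
\end{equation}
If $\delta W\ge3|M|A^{-2}$, this is immediate from $\phi=W^2$. If $0<\delta W<3|M|A^{-2}$ and $A$ is large, then $W\le\frac34$ and $AW/4\le1$, so that $\frac12M([0,AW/4])\ge cAW/8\ge3|M|W$. If $W\le0$, then $\phi=\phi'=0$ and $\mathcal J\phi\ge0$.

Fix such an $A$. We have $|g-xg'|=x^a|(1-a)\phi-\phi'|\le5x^aW_+$. Choose $y_0$ so negative that $5\beta^{-1}x^\beta\le A^{-2}|M|$ on $\supp g$. Then \eqref{Jbound} gives
\begin{equation}\label{subsol}
\mathcal Ag-\beta^{-1}(g-xg')+(H+\delta)x^{-\beta}g\ge0 .
\end{equation}

\emph{Conclusion.} By scaling, \eqref{subsol} says that $(\mathcal A-\partial_q)g_q\ge-(H+\delta)x^{-\beta}g_q$. Since $g'$ is Lipschitz and $\zeta_t$ has no atoms in $(0,\infty)$ when $\beta=1$, Dynkin's formula applies to $g_{1-t}(\zeta_t)$. As $g_q\to0$ uniformly when $q\to0$, we obtain
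\[
g(x)\le(H+\delta)\int_0^1\E_x\big[\zeta_{1-q}^{-\beta}g_q(\zeta_{1-q})\big]\td q=\frac{H+\delta}{c_\beta}\,\mathcal Kg(x).
\]
By \eqref{csbp}, $\zeta_t$ is compound Poisson. The Laplace transform of its jump law decays like $\lambda^{-\beta}$, so arbitrarily small positive jumps are possible. Hence $\zeta_t$ charges every open interval of $(0,\infty)$, and $\mathcal Kg>0$ on $(0,\infty)$. It follows that
\[
\mathcal Kg-g\ge\Big(1-\frac{H+\delta}{c_\beta}\Big)\mathcal Kg>0 .
\]
By \eqref{csbp} and dominated convergence $\mathcal Kg$ is continuous. So $\mathcal Kg-g$ has a positive minimum on $\supp g$.\qed

\end{document}
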